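\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\So}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\Co}{\mathscr C}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Long time motion of a rigid body in a compressible inviscid fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A strictly convex rigid body, with arbitrary mass and inertia, translates and rotates freely in a barotropic inviscid gas filling the rest of $\R^3$. For irrotational, compactly supported perturbations of rest of size $\eps$, we prove that the classical solution exists up to time $\exp(c/\eps)$. It is global if the pressure law is linearly degenerate at the background density, as for the Chaplygin gas. For every other pressure law the exponential lifespan is optimal. We also show that, after an initial layer, the body follows Kirchhoff's equations on every time window of length $O(1/\eps)$ within this lifespan. Since the body may keep tumbling and emitting sound, the existence proof uses no decay in time. Low frequencies are controlled by the conserved energy alone. High frequencies are controlled by an estimate with fading memory in retarded coordinates that follow the body, combined with a local energy estimate without loss of derivatives at its surface.
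\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long time dynamics of a free solid in a gas governed by the three dimensional compressible Euler equations. Rousset and Su \cite{RS} recently constructed classical solutions of this coupled system for short times. We ask how long small solutions last, and how the solid moves in the meantime. We answer both questions for irrotational flows around a strictly convex body in the whole space.

\subsection{Statement of the problem}

Let $\So\subset\R^3$ be a compact convex body whose boundary is smooth and has positive principal curvatures, and let $\F=\R^3\setminus\So$. The body has mass $m>0$ and a positive definite inertia matrix $J_0$, and its center of mass is the origin. At time $t$ it occupies $\So(t)=h(t)+Q(t)\So$, with $Q(t)\in SO(3)$, and the gas fills $\F(t)=\R^3\setminus\So(t)$. The velocity $\xi=(\ell,\omega)\in\R^6$ of the body in its own frame is defined by $h'=Q\ell$ and $Q'y=Q(\omega\times y)$. The unit normal $\nu$ points into the gas. With $\rho$ the density and $u$ the velocity of the gas, the system is the following.
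\begin{itemize}
\item Fluid equations:
\begin{equation}\label{euler}
\p_t\rho+\dv(\rho u)=0,\qquad \p_tu+u\cdot\nabla u+\rho^{-1}\nabla p(\rho)=0\qquad\text{in }\F(t).
\end{equation}
\item Rigid body equations:
\begin{equation}
mh''=-\int_{\p\So(t)}p\,\nu,\qquad (QJ_0\omega)'=-\int_{\p\So(t)}p\,(x-h)\times\nu .
\end{equation}
\item Boundary condition:
\begin{equation}
u\cdot\nu=\big(h'+(Q\omega)\times(x-h)\big)\cdot\nu\qquad\text{on }\p\So(t).
\end{equation}
\item Initial conditions:
\begin{equation}\label{init}
(\rho,u,\xi,h,Q)|_{t=0}=(\rho_0,u_0,\xi_0,0,I).
\end{equation}
\end{itemize}
The pressure law is smooth, with $p'>0$, on an interval around the background density. We normalize this density to $1$ and take $p(1)=0$, $p'(1)=1$. The sound speed is $c=\sqrt{p'(\rho)}$ and the enthalpy is $w=\int_1^\rho p'(s)s^{-1}\dd s$. The steepening of sound waves is measured by
\[
\kappa=1+\tfrac12p''(1).
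\]
A polytropic gas with exponent $\gamma$ has $\kappa=(\gamma+1)/2$. The Chaplygin gas $p=1-1/\rho$ has $\kappa=0$.

For an incompressible potential flow, the system reduces to an ODE \cite[Chapter VI]{Lamb}. Put $K(y)=(\nu,y\times\nu)\in\R^6$ on $\p\So$. Let $\phi_j$ be the harmonic function in $\F$ which vanishes at infinity and satisfies $\p_\nu\phi_j=K_j$. Set $\M=\operatorname{diag}(mI,J_0)$ and $\M_a=(\int_\F\nabla\phi_i\cdot\nabla\phi_j)_{i,j}$. Then \emph{Kirchhoff's equations} read
\begin{equation}\label{kirch}
\mathsf P'=\mathsf P\times\omega,\qquad \mathsf L'=\mathsf L\times\omega+\mathsf P\times\ell,\qquad(\mathsf P,\mathsf L)=(\M+\M_a)\xi .
\end{equation}
They are conservative and in general not integrable \cite{KO}. For incompressible flows with vorticity we refer to \cite{ORT,GST}.

Few results are available for a free body in a compressible inviscid fluid. Besides \cite{RS}, Feireisl and M\'acha \cite{FM} built weak solutions by convex integration, and Li and Wiedemann \cite{LW} obtained local measure-valued solutions and weak-strong uniqueness. We know of no earlier long time result for classical solutions.

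Without a body, small solutions of quasilinear wave equations in $\R^3$ live for a time $\exp(c/\eps)$ \cite{JK}, and they are global under the null condition \cite{Ch,Kl}. See \cite{Si85,Si91,CM} for lifespan and breakdown in the Euler equations. Outside a \emph{fixed} star-shaped obstacle, almost global existence is treated in \cite{KSS} for the Dirichlet condition and in \cite{RX} for the Neumann condition. The closest result to ours is that of Li and Yin \cite{LY}, who proved global existence for the irrotational Chaplygin gas outside a fixed convex obstacle. The planar problem is studied in \cite{HYY}.

The methods for fixed obstacles rely on decay in time, pointwise or integrated, near the obstacle. A free body behaves differently. It may tumble as in \eqref{kirch}, it carries a flow as large as the data, it keeps radiating, and its path is not known to stay near a straight line.

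\subsection{Main results}

Fix an integer $N\ge60$, set $k=\lfloor N/2\rfloor+1$, and fix $R_*\ge1$ with $\So\subset B(0,R_*/2)$.

\begin{thm}\label{main}
There are $\eps_0,c_0,C>0$ with the following property. Assume that
\begin{itemize}
\item $(\rho_0-1,u_0)\in H^N(\F)$ vanishes for $|x|\ge R_*$, and $\operatorname{curl}u_0=0$;
\item the compatibility conditions of \cite[Definition 2.3]{RS} hold on $\p\So$ up to order $N-1$;
\item $\|(\rho_0-1,u_0)\|_{H^N(\F)}+|\xi_0|\le\eps\le\eps_0$.
\end{itemize}
Then the classical solution of \eqref{euler}--\eqref{init} exists on $[0,T_\eps)$, where
\[
T_\eps=\exp(c_0/\eps)\quad\text{if }\kappa\ne0,\qquad T_\eps=+\infty\quad\text{if }\kappa=0 .
\]
For all $t<T_\eps$ it satisfies
\begin{equation}\label{bounds}
|\xi(t)|+\|\langle x-h\rangle(\rho-1,u)\|_{W^{k,\infty}(\F(t))}+\|\langle x-h\rangle^{-3/4}(\rho-1,u)\|_{H^N(\F(t))}\le C\eps .
\end{equation}
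\end{thm}

The natural time scale of \eqref{kirch} is $1/\eps$. Our second result describes the motion on this scale, uniformly in the starting time.

\begin{thm}\label{thmK}
For every $\alpha>0$ there are $t_\alpha,\eps_\alpha>0$ such that, for $\eps\le\eps_\alpha$ and $t_\alpha\le t_1<T_\eps$, the solutions of Theorem \ref{main} have the following properties.
\begin{enumerate}
\item At time $t_1$, for all $y\in\F$ and $x=h+Qy$,
\[
|\rho(x)-1|+\Big|Q^\intercal u(x)-\sum_{j=1}^6\xi_j\nabla\phi_j(y)\Big|\le\alpha\eps .
\]
\item If $\xi^K$ solves \eqref{kirch} with $\xi^K(t_1)=\xi(t_1)$, then
\[
|\xi(t)-\xi^K(t)|\le\alpha\eps\qquad\text{for }t_1\le t<\min\{T_\eps,\ t_1+(\alpha\eps)^{-1}\}.
\]
\end{enumerate}
\end{thm}

The lifespan in Theorem \ref{main} is optimal for every body, up to the value of $c_0$.

\begin{thm}\label{sharp}
Let $\kappa\neq0$. There is $C$ such that, for all small $\eps$, some smooth data satisfying the assumptions of Theorem \ref{main} have no classical solution on $[0,\exp(C/\eps)]$.
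\end{thm}

Thus all small solutions in this class are global if and only if $\kappa=0$.

\begin{rmk}
Unlike the local theory of \cite{RS}, our results exclude vorticity, entropy variations and outer walls. Convexity ensures that sound rays leave the body. It is needed only for Proposition \ref{near} and Lemma \ref{collar}. When $\kappa=0$, we do not determine the limit of $\xi(t)$ as $t\to\infty$ at fixed $\eps$.
\end{rmk}

Let us describe the proof of Theorem \ref{main}. To estimate the solution at time $t_0$, we integrate over the past with the weight $(\Lambda+t_0-t)^{-5/4}$. This weight is integrable, so every term controlled by the conserved energy is bounded independently of $t_0$. We may therefore work modulo lower order terms, and we need no information on the trajectory beyond $|\xi|\lesssim\eps$.

Far from the body we use the retarded coordinates of Newman and Unti \cite{NU}, based on a smoothed trajectory. Foliations that follow a moving center also appear in \cite{LOS}. Our multiplier is of the $r^p$ type introduced by Dafermos and Rodnianski \cite{DR}; see \cite{FaM} for its use with the null condition. The time weight forces the exponent $p$ to be negative, and then the multiplier has the wrong sign on incoming waves. We recover positivity by commuting with $r\p_r$, whose favorable effect is known from the higher order $r^p$ hierarchy \cite{Mo}.

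Near the body we eliminate the ODE, which leaves a nonlocal Robin condition for the enthalpy. Morawetz multipliers \cite{Mor} transversal to the boundary produce a boundary term without sign. We use instead multipliers that degenerate in a layer of width $\lambda^{-2/3}$ at frequency $\lambda$, the usual scale of diffraction \cite{MS,Ta}. The near estimate involves the far region essentially through derivatives tangent to outgoing cones. These gain a power of the radius, which lets us close the two estimates together. Finally, sharp decay in space comes from integrating a Burgers equation along outgoing rays, in the spirit of \cite{Ho,LR}. Only this step depends on $\kappa$ or restricts the time.

\subsection{Organization of the paper}
Section \ref{sec2} introduces the two systems of coordinates and the bootstrap assumption. Sections \ref{sec3} and \ref{sec4} contain the estimates far from and close to the body, which are combined in Section \ref{sec5}. Theorem \ref{main} is proved in Section \ref{sec6}, and the other two theorems in Section \ref{sec7}. The boundary layer estimate is in the appendix.

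\subsection{Notations}
We write $\p=(\p_t,\nabla)$, $g_0=\operatorname{diag}(-1,1,1,1)$ and $\Box=-\p_t^2+\Delta$. Repeated Greek indices are summed from $0$ to $3$. For a family $Z$ of vector fields, $Z^I$ is an ordered product of $|I|$ of them, and $|Z^{\le n}f|=\sum_{|I|\le n}|Z^If|$. We put $\F_s=\F\cap B(0,s)$ and $d=\operatorname{dist}(\cdot,\So)$. Constants may depend on $\So,\M,p,N,R_*$, but never on $\eps$ or on the time interval. Dependence on a parameter that has not yet been fixed is shown by a subscript.

\section{Formulation in coordinates following the body}\label{sec2}

\subsection{Local solutions}
We use \cite[Theorem 1.1]{RS} with constant entropy. In a smooth bounded container, $H^N$ data that are compatible up to order $N-1$ generate a unique local solution. Its space-time derivatives of order at most $N$ are continuous in time with values in $L^2$, and $\xi\in C^N$. The existence time is bounded below in terms of the geometry, the norm of the data and the range of the density \cite[Section 5, Step 1]{RS}.

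Taking large balls as containers and using finite speed of propagation, we obtain a maximal solution of \eqref{euler}--\eqref{init} on some $[0,T^*)$, with $(\rho,u)=(1,0)$ for $|x|\ge R_*+t$. It can be continued past any finite time up to which $\|(\rho-1,u)\|_{H^N}+|\xi|$ stays bounded and $\rho$ stays close to $1$.

The flow remains irrotational. Thus $u=\nabla\Phi$ and $w=-\p_t\Phi-\frac12|\nabla\Phi|^2$, where $\Phi=0$ for $|x|\ge R_*+t$. The mass equation becomes
\begin{equation}\label{pot}
\Box\Phi=2\nabla\Phi\cdot\nabla\p_t\Phi+\nabla^2\Phi(\nabla\Phi,\nabla\Phi)+(1-c^2)\Delta\Phi=:-H^{\alpha\beta}(\p\Phi)\p_\alpha\p_\beta\Phi ,
\end{equation}
with $H$ smooth and symmetric, and $H(0)=0$. The energy
\[
\tfrac12\xi\cdot\M\xi+\int_{\F(t)}\Big(\tfrac12\rho|u|^2+\int_1^\rho w(s)\,\dd s\Big)\dd x
\]
is conserved. Together with Hardy's inequality, this gives
\begin{equation}\label{energy}
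|\xi(t)|\le C\eps,\qquad\|\p\Phi(t)\|_{L^2}+\|\langle x-h\rangle^{-1}\Phi(t)\|_{L^2}\le C\eps ,
\end{equation}
the second bound being valid as long as $|\p\Phi|$ is small.

\subsection{The frame of the body}
For $y\in\F$ set $\varphi(t,y)=\Phi(t,h+Qy)$ and
\[
V=\nabla\varphi,\qquad U=\ell+\omega\times y,\qquad b=V-U,\qquad\mathcal D=\p_t+b\cdot\nabla .
\]
We keep the names $\rho,p,w,c$. With $\mathcal B(\xi)=(m\ell\times\omega,(J_0\omega)\times\omega)$, the system reads
\begin{gather}
w=-\p_t\varphi+U\cdot V-\tfrac12|V|^2,\qquad c^{-2}\mathcal Dw+\Delta\varphi=0,\qquad\mathcal DV+\omega\times V+\nabla w=0,\label{bf}\\
b\cdot\nu=\p_\nu\varphi-\xi\cdot K=0\ \text{ on }\p\So,\qquad\M\xi'=\mathcal B(\xi)-\int_{\p\So}pK.\label{ode}
\end{gather}
Define a symmetric matrix $a$ and operators $P$, $\K$ by
\[
Pf=-\p_\alpha(a^{\alpha\beta}\p_\beta f)=\p_t(c^{-2}\mathcal Df)+\dv(c^{-2}b\,\mathcal Df)-\Delta f,\qquad\K f=K\cdot\M^{-1}\int_{\p\So}fK .
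\]
The operator $\K$ is symmetric and nonnegative on $L^2(\p\So)$, and has a smooth kernel. Since $b\cdot\nu=0$,
\begin{equation}\label{conormal}
\textstyle\sum_{j=1}^3\nu_ja^{j\beta}\p_\beta=\p_\nu\qquad\text{on }\p\So .
\end{equation}

\begin{lem}\label{enth}
We have $Pw=|\nabla^2\varphi|^2-(\Delta\varphi)^2$ in $\F$ and $\p_\nu w-\K w=G_0$ on $\p\So$, where
\[
G_0=\K(p-w)-K\cdot\M^{-1}\mathcal B(\xi)+\nabla^2d(b,b)-\big(\omega\times(V+b)\big)\cdot\nabla d .
\]
\end{lem}
\begin{proof}
The divergence of the last equation in \eqref{bf} gives $\mathcal D(c^{-2}\mathcal Dw)-\Delta w=|\nabla^2\varphi|^2$. As $\dv b=\Delta\varphi$, the first claim follows. The field $\mathcal D$ is tangent to the boundary, so there
\[
0=\mathcal D(b\cdot\nabla d)=\mathcal DV\cdot\nu-\xi'\cdot K-(\omega\times b)\cdot\nu+\nabla^2d(b,b).
\]
It remains to substitute $\mathcal DV$ and $\xi'$ from \eqref{bf} and \eqref{ode}.
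\end{proof}

We identify $\overline\F$ with $\p\So\times[0,\infty)$ by normal coordinates. We extend $G_0$ to $\F$ by taking $K$ independent of $d$, letting $\K$ act on each slice, and multiplying by a cutoff supported in $\{d<1\}$.

\subsection{Retarded coordinates}
Extend $h$ by $0$ for $t<0$, and let $z$ be its convolution with a fixed mollifier supported in $(0,1)$. By \eqref{energy}, $|z-h|\le C\eps$ and $|z^{(j)}|\le C_j\eps$ for all $j\ge1$. Since $|\dot z|<1$, the formulas
\[
t=\tau+r,\qquad x=z(\tau)+r\theta,\qquad r>0,\quad\theta\in\mathbb S^2,
\]
define smooth coordinates away from the curve $x=z(t)$. We use them for $r\ge R_*$. There
\begin{equation}\label{compare}
|Qy-r\theta|\le C\eps r ,
\end{equation}
so this region lies in the gas. In it $\Phi$ vanishes for $\tau\le-R_*$, and we extend $\Phi$ by zero to $t<0$. Let $D=1-\dot z(\tau)\cdot\theta$, and let $\Pi$ be the projection on $\theta^\perp$. Then
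\begin{equation}\label{diff}
D\,\dd\tau=\dd t-\theta\cdot\dd x,\qquad\dd r=\dd t-\dd\tau,\qquad r\,\dd\theta=\Pi(\dd x-\dot z\,\dd\tau),
\end{equation}
and the volume element is $\dd t\,\dd x=Dr^2\dd\tau\,\dd r\,\dd\theta$. We introduce
\[
L=\p_r=\p_t+\theta\cdot\nabla,\quad Y=rL,\quad\Omega=r\theta\times\nabla,\quad\Gamma=(Y,\Omega),\quad\bar\p=r^{-1}\Gamma,\quad Z=(\p,\Gamma).
\]
The $\Omega_i$ are the rotation fields of $\mathbb S^2$. They commute with $Y$ and $\p_\tau$, and $\sum\Omega_i^2=\Delta_\theta$.

The symbol $\Co$ stands for any smooth function of $\theta$, $1/r$ and finitely many $z^{(j)}(\tau)$, $j\ge1$, and $\Co\,\Gamma$ stands for a linear combination with such coefficients. This class of bounded functions is stable under $Z$, and
\begin{equation}\label{frame}
\nabla=-\theta\p_t+r^{-1}\Co\,\Gamma,\qquad\p_\tau=D\p_t+r^{-1}\Co\,\Gamma,\qquad\Gamma=r\Co\,\p,\qquad[\p,\Gamma]=\Co\,\p,\qquad\p r=\Co .
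\end{equation}
In particular $|Z^{\le n}f|$ is comparable to $|(\p_\tau,\Gamma)^{\le n}f|$.

\begin{lem}\label{box}
There are smooth vector valued functions $f_I$ on $\mathbb S^2$ such that
\[
P_0\psi:=rD\,\Box(\psi/r)=-2\p_\tau\p_r\psi+r^{-2}\mathcal E\psi,\qquad\mathcal E=Y^2-Y+\Delta_\theta+\sum_{|I|\le2}\dot z(\tau)\cdot f_I(\theta)\,\Gamma^I .
\]
\end{lem}
\begin{proof}
By \eqref{diff}, the inverse metric multiplied by $D$ has zero $\tau\tau$ and $\tau\theta$ components. Its $\tau r$, $rr$ and $r\theta$ components are $-1$, $2-D$ and $\Pi\dot z/r$. Its angular part is $Dr^{-2}$ times that of $\mathbb S^2$. Write $\Box$ in divergence form with the density $Dr^2$. The terms of $D\Box f$ containing $\p_\tau$ add up to $-2r^{-1}\p_\tau\p_r(rf)$. The others are affine in $\dot z$, homogeneous of degree $-2$ in $r$, and reduce to the Laplacian in $(r,\theta)$ when $\dot z=0$.
\end{proof}

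\subsection{The bootstrap assumption}
In Sections \ref{sec3}--\ref{sec5} we assume, for some $T<T^*$ and some small $\eta\ge\eps$, that
\begin{equation}\label{boot}
\mathcal A(t):=\sup_{\F(t)}|\p^{\le k}\p\Phi(t)|+\sup_{r\ge R_*}r|Z^{\le k}\p\Phi(t)|\le\eta\qquad\text{for }0\le t\le T .
\end{equation}
We fix $t_0\in(0,T]$ and a parameter $\Lambda\ge1$, and set
\[
\mu(t)=(\Lambda+t_0-t)^{-5/4},\qquad[f]^2=\int_0^{t_0}\mu(t)f(t)^2\,\dd t .
\]
Note that $[1]\le2$, whatever the values of $t_0$ and $\Lambda$.

\section{Estimates far from the body}\label{sec3}

For $r\ge R_*$ let $e_n=|Z^{\le n}\p\Phi|+r^{-1}|\Phi|$. By \eqref{frame},
\begin{equation}\label{en}
|\p Z^{\le n}\Phi|+r^{-1}|Z^{\le n+1}\Phi|\lesssim e_n .
\end{equation}

\begin{prop}\label{far}
There are $\delta\in(0,\frac12)$ and $R_0\ge2R_*$ such that the following holds for $\eta$ small. With $W=r^{-1/4}(\Lambda+t_0-t+r/\delta)^{-5/4}$,
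\[
\int_{t=t_0,\ r\ge2R_0}We_N^2\,\dd x+\int_0^{t_0}\!\!\int_{r\ge2R_0}\frac Wr\,e_N^2\,\dd x\,\dd t\le C\eps^2+C\big[\|e_N\|_{L^2(R_0\le r\le2R_0)}\big]^2 .
\]
All constants are independent of $t_0$ and $\Lambda$.
\end{prop}

\begin{proof}
Since $W\le\mu\le1$, the estimate with $e_0$ on the left follows from \eqref{energy}. We pass from $e_{n-1}$ to $e_n$ for $1\le n\le N$.

\smallskip
\textbf{Step 1.} \emph{The commuted equation.} Consider the finite family of functions
\[
\psi=Y^j\Omega^I(r\p^\gamma\Phi),\qquad j+|I|+|\gamma|=n .
\]
Put $\psi^-=Y^{j-1}\Omega^I(r\p^\gamma\Phi)$ if $j\ge1$, and $\psi^-=0$ otherwise. Reordering the fields by means of \eqref{frame} and \eqref{en}, we find
\begin{equation}\label{equiv}
|\p\psi|\lesssim re_n,\qquad re_n\lesssim\sum_\psi|\p\psi|+re_{n-1},\qquad|\bar\p\psi|+r^{-1}|\Delta_\theta\psi^-|\lesssim e_n\ \text{ if }\gamma\neq0 .
\end{equation}
Let $g=g_0+H(\p\Phi)$ and $\mathcal L\psi=r^2\p_\alpha(r^{-2}g^{\alpha\beta}\p_\beta\psi)$. We claim that
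\begin{equation}\label{comm}
\mathcal L\psi=jr^{-2}(Y\psi+\Delta_\theta\psi^-)+O(\eta e_n+e_{n-1}).
\end{equation}
Indeed $(Y+1)\p_r=\p_rY$ and $(Y+1)r^{-2}=r^{-2}(Y-1)$. Hence, by Lemma \ref{box},
\begin{align*}
P_0\psi-(Y+1)^j\Omega^IP_0(r\p^\gamma\Phi)&=r^{-2}\big(\mathcal EY^j\Omega^I-(Y-1)^j\Omega^I\mathcal E\big)(r\p^\gamma\Phi)\\
&=jr^{-2}(Y^2+\Delta_\theta)\psi^-+O(\eps e_n+e_{n-1}).
\end{align*}
By \eqref{pot}, $P_0(r\p^\gamma\Phi)=-rD\,\p^\gamma(H^{\alpha\beta}\p_\alpha\p_\beta\Phi)$. Applying $(Y+1)^j\Omega^I$ gives the principal term $-DH^{\alpha\beta}\p_\alpha\p_\beta\psi$, commutators bounded by $Cr|H|e_n$, and products. Each product is $O(r)$ times at least two factors $Z^{I'}\p\Phi$, each with $|I'|\le n$, of total order at most $n+1$. All factors but the highest have order at most $k$. By \eqref{boot}, the commutators and the products are therefore $O(\eta e_n)$. Finally, since $|H|+|\p H|\lesssim\eta/r$ and $P_01=O(\eps r^{-2})$,
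\[
\mathcal L\psi=D^{-1}P_0\psi+H^{\alpha\beta}\p_\alpha\p_\beta\psi+O(\eps r^{-2}|\psi|+\eta r^{-1}|\p\psi|).
\]
As $D=1+O(\eps)$, this proves \eqref{comm}.

\smallskip
\textbf{Step 2.} \emph{The multiplier.} In the coordinates $(\tau,r,\theta)$, for $t\le t_0$,
\[
r\p_rW=-2qW\quad\text{with}\quad\tfrac18\le q\le\tfrac34,\qquad r|\p_\tau W|\le\tfrac54\delta W .
\]
Let $X=W(L+\delta\p_t)$ and $\J^\alpha=r^{-2}\big(g^{\alpha\beta}\p_\beta\psi\,X\psi-\frac12X^\alpha g(\p\psi,\p\psi)\big)$. Then $r^2\p_\alpha\J^\alpha=\mathcal L\psi\,X\psi+B$, where
\[
B=g^{\alpha\beta}\p_\beta\psi\,\p_\alpha X^\sigma\p_\sigma\psi-\tfrac12r^2\p_\alpha(r^{-2}X^\alpha)\,g(\p\psi,\p\psi)-\tfrac12(Xg)(\p\psi,\p\psi).
\]
By \eqref{diff} and \eqref{boot}, setting $H=0$ and $\dot z=0$ in the coefficients of this quadratic form changes it by $O(\eta Wr^{-1}|\p\psi|^2)$. In that case we can compute with the density $\dd\tau\,\dd r\,\dd\theta$ and the form $-2\psi_\tau\psi_r+\psi_r^2+r^{-2}|\Omega\psi|^2$. The fields $W\p_r$ and $W\p_\tau$ contribute, respectively,
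\begin{gather*}
(\tfrac12W_r-W_\tau)\psi_r^2+(r^{-1}W-\tfrac12W_r)\,r^{-2}|\Omega\psi|^2,\\
-W_r\psi_\tau^2+W_r\psi_\tau\psi_r-\tfrac12W_\tau(\psi_r^2+r^{-2}|\Omega\psi|^2).
\end{gather*}
Using \eqref{comm} and Young's inequality, we obtain, with $C$ independent of $\delta$,
\begin{equation}\label{div}
\begin{aligned}
\frac{r^3}W\p_\alpha\J^\alpha\ge{}&(j-q)(L\psi)^2+(1+q)r^{-2}|\Omega\psi|^2+jr^{-1}\Delta_\theta\psi^-\,L\psi+\tfrac\delta8(\p_t\psi)^2\\
&-C\delta\big(|\bar\p\psi|^2+r^{-2}|\Delta_\theta\psi^-|^2\big)-Cr^2e_n(\eta e_n+e_{n-1}).
\end{aligned}
\end{equation}

\smallskip
\textbf{Step 3.} \emph{Positivity.} We first consider $\gamma=0$. For $0\le j\le n+1$ set
\[
A_j^2=r^{-2}\sum_{|I|=n+1-j}|Y^j\Omega^I(r\Phi)|^2 .
\]
We have $|\Delta_\theta f|^2\le3\sum_i|\Omega_i^2f|^2$. Hence, at fixed $j$, the sum over $I$ of the first three terms on the right of \eqref{div} is at least
\[
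\mathcal Q_j=(j-q)A_{j+1}^2+(1+q)A_j^2-\sqrt3\,j\,A_{j+1}A_{j-1}.
\]
The form $\mathcal Q_0$ is indefinite. However,
\[
2\mathcal Q_0+\mathcal Q_1=2(1+q)A_0^2+(1-q)A_1^2+(1-q)A_2^2-\sqrt3A_0A_2
\]
is uniformly positive definite, because $8(1-q^2)\ge\frac72>3$. For $j\ge2$ we have $\mathcal Q_j\ge A_{j+1}^2-CA_{j-1}^2$. So we can take $\lambda_0=2$, $\lambda_1=1$, and then successively small $\lambda_2,\dots,\lambda_n>0$, such that
\[
\sum_{j=0}^n\lambda_j\mathcal Q_j\ge c_1\sum_{j=0}^{n+1}A_j^2 ,
\]
with $c_1>0$ depending only on $N$. We fix $\delta$ so small that half of this absorbs the terms with factor $C\delta$ in \eqref{div}.

If $\gamma\ne0$, all terms of \eqref{div} containing $\bar\p\psi$ or $\psi^-$ are $O(e_n^2)$ by \eqref{equiv}. Let $\J_n$ be the sum of all the currents, with weight $\lambda_j$ if $\gamma=0$ and weight $1$ otherwise. Since $|\p\psi|\lesssim|\p_t\psi|+|\bar\p\psi|$, \eqref{equiv} gives, for some $c_2>0$,
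\[
\frac rW\,\p_\alpha\J_n^\alpha\ge(2c_2-Cr^{-2}-C\eta)e_n^2-Ce_{n-1}^2\ge c_2e_n^2-Ce_{n-1}^2
\]
when $r\ge R_0$, provided $R_0$ is large and $\eta$ is small.

\smallskip
\textbf{Step 4.} \emph{Integration.} For $\eta$ small, $L+\delta\p_t$ is uniformly timelike for $g$, so $-\J^0\gtrsim Wr^{-2}|\p\psi|^2$. Let $\chi(r)\ge0$ vanish for $r\le R_0$ and equal $1$ for $r\ge2R_0$. We integrate $\p_\alpha(\chi\J_n^\alpha)$ over $0\le t\le t_0$. This is justified by Friedrichs' lemma, since $\p\psi\in C_tL^2$, $\mathcal L\psi\in L^2$ and $g$ is Lipschitz. Nothing comes from $t=0$ or from infinity, where $\chi\Phi$ vanishes with its derivatives. The term containing $\p\chi$ is bounded by $C\mu e_N^2$ and supported in $R_0\le r\le2R_0$. With \eqref{equiv}, this completes the induction.
\end{proof}

From now on $\delta$ and $R_0$ are fixed, and $R_1=4R_0$.

\section{Estimates close to the body}\label{sec4}

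In this section we work in the variables $(t,y)$. We write $\|\cdot\|_s$ for the norm of $L^2((0,t_0)\times\F_s)$, and
\[
\tilde\p=\Big(\p_t+\frac y{|y|}\cdot\nabla,\ \frac y{|y|}\times\nabla\Big).
\]

\subsection{A linear local energy estimate}

\begin{prop}\label{near}
Let $R\ge2R_1$. Let $a$ be any symmetric matrix which satisfies \eqref{conormal} and is close enough to $g_0$ in $C^2([0,t_0]\times\overline{\F_{2R}})$, depending on $R$ only. Suppose that $\p^{\le2}v,\ \p^{\le1}G\in C_tL^2$, that $Pv=F$, and that $\p_\nu v-\K v=G$ on $\p\So$. Then
\[
\sup_{t\le t_0}\|\p v(t)\|_{L^2(\F_{R_1})}+\|\p v\|_{R_1}\le C\mathcal N,
\]
where $C$ is independent of $R$ and $t_0$, and
\begin{align*}
\mathcal N={}&R^{-1/2}\|\mathbf 1_{|y|\ge R}\,\tilde\p v\|_{2R}+R^{-1}\|\p v\|_{2R}\\
&+C_R\big(\|F\|_{2R}+\|\p^{\le1}G\|_{2R}+\|v\|_{2R}+\|(\p^{\le1}v,G)(0)\|_{L^2(\F_{2R})}\big).
\end{align*}
\end{prop}

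\begin{proof}
\textbf{Step 1.} \emph{Away from the boundary.} Let $d_0$ be given by Lemma \ref{collar}. Choose a smooth $f$ with $f=0$ on $[0,d_0/8]$, $f''>0$ on $(d_0/8,\infty)$, and $f'(d)=1-1/d$ for $d\ge2$. Then $\Theta=f(d)$ is convex, and its Hessian is positive definite where $d>d_0/8$. Moreover
\[
1-|\nabla\Theta|\gtrsim\langle y\rangle^{-1},\qquad\nabla\Theta=y/|y|+O(|y|^{-1}).
\]
Choose a smooth $\beta_1\ge0$, compactly supported in $\F_{2R_1}\cap\{d>d_0/8\}$ and positive on $\overline{\F_{R_1}}\cap\{d\ge d_0/4\}$, such that $\nabla^2\Theta\ge2\beta_1$. Let $\chi=\chi_0(|y|/R)\ge0$ equal $1$ for $|y|\le R$ and $0$ for $|y|\ge2R$. Set
\begin{gather*}
X=\chi(\p_t+\nabla\Theta\cdot\nabla),\qquad\beta_0=\tfrac12\chi\Delta\Theta-\beta_1,\\
\J^\alpha=a^{\alpha\beta}\p_\beta v\,(Xv+\beta_0v)-\tfrac12X^\alpha a(\p v,\p v).
\end{gather*}
Then $\p_\alpha\J^\alpha=-F(Xv+\beta_0v)+B$. When $a=g_0$,
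\begin{align*}
B={}&\chi\nabla^2\Theta(\nabla v,\nabla v)-\beta_1(|\nabla v|^2-v_t^2)+v\nabla\beta_0\cdot\nabla v\\
&+(\nabla\chi\cdot\nabla v)(v_t+\nabla\Theta\cdot\nabla v)-\tfrac12\nabla\chi\cdot\nabla\Theta\,(|\nabla v|^2-v_t^2).
\end{align*}
With $\hat y=y/|y|$, the second line equals
\[
\tfrac12(\hat y\cdot\nabla\chi)\big((v_t+\hat y\cdot\nabla v)^2-|\hat y\times\nabla v|^2\big)+O(R^{-2}|\p v|^2).
\]
Thus, for $a$ close to $g_0$ and some $c_1>0$,
\[
B\ge\beta_1|\p v|^2-\frac CR\mathbf 1_{|y|\ge R}|\tilde\p v|^2-\frac C{R^2}|\p v|^2-C_Rv^2,\qquad-\J^0\ge\frac{c_1\chi}{\langle y\rangle}|\p v|^2-C_Rv^2 .
\]
Near $\p\So$ we have $X=\p_t$ and $\beta_0=0$. By \eqref{conormal}, for $t_1\le t_0$,
\[
\Big(-\int_\F\J^0+\frac12\int_{\p\So}v\,\K v\Big)\Big|_0^{t_1}+\int_0^{t_1}\!\!\int_\F B=\int_0^{t_1}\!\!\int_\F F(Xv+\beta_0v)-\int_0^{t_1}\!\!\int_{\p\So}Gv_t .
\]
We may assume that $G$ is supported in $\{d<1\}$. With the product measure on $\p\So\times(0,1)$,
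\[
-\int_0^{t_1}\!\!\int_{\p\So}Gv_t=\int_0^{t_1}\!\!\int(\p_dG\,\p_tv-\p_tG\,\p_dv)+\int G\,\p_dv\,\Big|_0^{t_1}.
\]
We bound $v(t_1)$ and $G(t_1)$ in $L^2(\F_{2R})$ by the inequality $\|v(t_1)\|^2\le\|v(0)\|^2+2\|v\|_{2R}\|\p_tv\|_{2R}$ and its analogue for $G$. Since $\K\ge0$, Young's inequality gives
\begin{equation}\label{morawetz}
\sup_{t\le t_0}\|\p^{\le1}v(t)\|_{L^2(\F_{R_1})}+\|\mathbf 1_{d\ge d_0/4}\,\p v\|_{R_1}\le C\mathcal N .
\end{equation}

\textbf{Step 2.} \emph{The boundary layer.} If $t_0\le3$, \eqref{morawetz} suffices. Otherwise take $\chi_1\in C_c^\infty(0,t_0)$ equal to $1$ on $[1,t_0-1]$, with derivatives bounded independently of $t_0$. Take also $\chi_2\in C_c^\infty([0,d_0))$ equal to $1$ on $[0,d_0/2]$. We apply Lemma \ref{collar} to $\chi_1(t)\chi_2(d)v$. The commutator $[P,\chi_1\chi_2]v$ is bounded in $L^2$ by \eqref{morawetz}. The boundary datum $\chi_1G$ is bounded in $H^{1/2}$ by the trace theorem. This gives the missing part of $\|\p v\|_{R_1}$.
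\end{proof}

\subsection{Nonlinear terms and normal derivatives}
Set
\[
E_s(t)=\|\p^{\le N+1}\varphi(t)\|_{L^2(\F_s)}+\sum_{j\le N}|\xi^{(j)}(t)|,\qquad E'_s(t)=\|\p^{\le N}\varphi(t)\|_{L^2(\F_s)} .
\]
The equations give $E_s(0)\le C_s\eps$. Starting from \eqref{energy} and \eqref{boot}, and using the chain rule and \eqref{ode} alternately, we get
\begin{equation}\label{low}
|\p^{\le k}(\p\varphi,\xi)|\le C_s\eta\qquad\text{in }\F_s .
\end{equation}
Consider a product of at least two derivatives of $(\p\varphi,\xi)$, each of order between $0$ and $N$, of total order at most $N+1$, multiplied by a smooth function of $(y,Q,\p\varphi,\xi)$. We call a sum of such terms a \emph{remainder}. All factors but the highest are controlled by \eqref{low}. So a remainder is bounded in $L^2(\F_s)$ by $C_s\eta E_s$.

Define $v=\p_t^{N-1}w$, $F=Pv$ and $G=\p_t^{N-1}G_0$. By \eqref{bf} and Lemma \ref{enth}, both $\p^{\le1}(v+\p_t^N\varphi)$ and $F$ are remainders. The same holds for $\p^{\le1}G$, up to the action of $\K$ on the quadratic term $p-w$. The operator $\K$ commutes with $\p_t$ and $\p_d$ and is smoothing along $\p\So$. Therefore
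\begin{equation}\label{FG}
\|\big(F,\ \p^{\le1}G,\ \p^{\le1}(v+\p_t^N\varphi)\big)(t)\|_{L^2(\F_s)}\le C_s\eta E_s(t),\qquad s\ge R_1 .
\end{equation}
Proposition \ref{near} remains valid for this $v$, multiplied by any smooth function of $t$. To see this, replace the last time derivative by a difference quotient and pass to the limit.

In the variables $(t,y)$, the original derivatives become $\p_t-U\cdot\nabla$ and $Q\nabla$. So $\p_t^i\nabla_x^j\Phi-Q^{\otimes j}\p_t^i\nabla_y^j\varphi$ is a remainder for $i+j\le N+1$. We also have $|\bar\p\p_t^N\Phi|\le r^{-1}e_N$. Let $s\ge3R_0$ and $R\geq 2R_1$, and let $\eta$ be small depending on $s$ and $R$. With \eqref{energy} and \eqref{compare} we obtain, at each time,
\begin{gather}
\|e_N\|_{L^2(R_0\le r\le2R_0)}\le CE_{3R_0},\qquad E_s\le CE_{3R_0}+C\|e_N\|_{L^2(2R_0\le r\le2s)}+C_s\eps,\label{match}\\
\|\tilde\p v\|_{L^2(R\le|y|\le2R)}\le CR^{-1}\|e_N\|_{L^2(2R_0\le r\le4R)}+C_R\eta E_{2R}.\label{gain}
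\end{gather}

\begin{lem}\label{ell}
At each time, $E_{3R_0}\le C\big(\|\p v\|_{L^2(\F_{R_1})}+\eta E_{R_1}+E'_{R_1}+\eps\big)$.
\end{lem}
\begin{proof}
Differentiate the ODE in \eqref{ode} at most $N-1$ times. By \eqref{energy}, \eqref{low} and the trace inequality,
\[
\sum_{j\le N}|\xi^{(j)}|\lesssim\eps+\|\p^{\le N}\varphi\|_{L^2(\p\So)}\lesssim\eps+(E_{3R_0}E'_{3R_0})^{1/2}.
\]
The derivatives $\p\p_t^N\varphi$ are controlled by \eqref{FG}. For $j\le N-1$ we have
\[
\Delta\p_t^j\varphi=\p_t^{j+2}\varphi+f_j\ \text{ in }\F,\qquad\p_\nu\p_t^j\varphi=\xi^{(j)}\cdot K\ \text{ on }\p\So,
\]
where $\nabla^{\le N-1-j}f_j$ is a remainder. Local regularity for the Neumann problem now bounds $\p_t^j\varphi$ in $H^{N+1-j}$, successively for $j=N-1,\dots,0$, on domains decreasing from $\F_{R_1}$ to $\F_{3R_0}$. We conclude by Young's inequality.
\end{proof}

\section{Uniform estimates}\label{sec5}

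\begin{prop}\label{unif}
There are $\eta>0$ and $C$, independent of $T$, such that \eqref{boot} implies
\[
E_{3R_0}(t)+\|r^{-3/4}e_N(t)\|_{L^2(r\ge2R_0)}\le C\eps\qquad\text{for }0\le t\le T .
\]
\end{prop}
\begin{proof}
Let $\mathcal Y=[E_{3R_0}]$, which is finite. Let $\Lambda\ge R\ge2R_1$, and let $\eta$ be small depending on $R$. For $2R_0\le r\le4R$ we have $\mu\le CR^{5/4}W/r$. Hence Proposition \ref{far} and \eqref{match} give
\begin{equation}\label{loss}
\big[\|e_N\|_{L^2(2R_0\le r\le4R)}\big]+[E_{2R}]\le CR^{5/8}\mathcal Y+C_R\eps .
\end{equation}
We apply Proposition \ref{near} to $\mu^{1/2}v$. Its boundary datum is $\mu^{1/2}G$, and
\[
P(\mu^{1/2}v)=\mu^{1/2}\big(F+O(\Lambda^{-1}|\p^{\le1}v|)\big).
\]
By \eqref{FG}, \eqref{gain} and \eqref{loss}, the corresponding quantity $\mathcal N$ satisfies
\begin{equation}\label{loop}
\mathcal N\le CR^{-3/8}\mathcal Y+C_R(\eta+\Lambda^{-1})\mathcal Y+C_R[E'_{2R}]+C_R\eps .
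\end{equation}
By Lemma \ref{ell}, $\mathcal Y$ is bounded by an expression of the same form.

For every $\sigma\in(0,1)$ we claim that
\[
[E'_{2R}]\le C\sigma[E_{2R}]+C_{R,\sigma}\eps .
\]
If $t_0\le\sigma$, this follows by integrating from $t=0$. Otherwise, divide $[0,t_0]$ into intervals $I$ of length between $\sigma$ and $2\sigma$. On each of them $\mu$ varies by a bounded factor, and on $I\times\F_{2R}$ we have $\|\varphi\|_{H^N}\le\sigma\|\varphi\|_{H^{N+1}}+C_{R,\sigma}\|\varphi\|_{L^2}$. Since $[\|\varphi\|_{L^2(\F_{2R})}]\le C_R\eps$ by \eqref{energy}, the claim follows.

We now fix $R$ large, then $\sigma$ small and $\Lambda$ large, and finally $\eta$ small. All multiples of $\mathcal Y$ are absorbed, and we obtain $\mathcal Y+[E_{2R}]+\mathcal N\le C\eps$.

It remains to estimate the solution at $t=t_0$. There $W$ is comparable to $r^{-3/2}$, so Proposition \ref{far} gives the bound on $e_N$. Integrating $\frac{\dd}{\dd t}(\mu E_{R_1}'^{\,2})$ gives $E'_{R_1}(t_0)\le C\eps$. The supremum in Proposition \ref{near}, together with \eqref{FG} and Lemma \ref{ell}, then gives $E_{3R_0}(t_0)\le C\eps+C\eta E_{R_1}(t_0)$. By \eqref{match} the last term can be absorbed. Since $t_0$ is arbitrary, the proof is complete.
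\end{proof}

We fix this value of $\eta$. Interpolating with the energy gives pointwise bounds with a small loss.

\begin{lem}\label{point}
Under \eqref{boot}, for $t\le T$, $r\ge8R_0$ and $j\le N-3$,
\[
r^{1/2}|Z^{\le j}\Phi|+r|Z^{\le j}\p\Phi|\le C\eps\,r^{\frac{3(j+3)}{4N}} .
\]
\end{lem}
\begin{proof}
Given such a point $(\tau_0,r_0,\theta_0)$, let $\mathcal O=[\tau_0-1,\tau_0]\times[r_0/2,r_0]\times\mathbb S^2$. This set lies in $\{t\le T\}$. We define its Sobolev spaces in the variables $(\tau,\log r,\theta)$, in which it has a fixed size. The corresponding measure is comparable to $r_0^{-3}\dd t\,\dd x$, and $t$ ranges over an interval of length at most $r_0$. So \eqref{energy} and Proposition \ref{unif} give
\[
\|\p\Phi\|_{L^2(\mathcal O)}\lesssim\eps r_0^{-1},\qquad\|\p\Phi\|_{H^N(\mathcal O)}\lesssim\eps r_0^{-1+3/4}.
\]
Each set on which $\tau$ and $r$ are constant is a round sphere of radius $r$ in a time slice. The trace inequality bounds $r\|f\|^2_{L^2(\mathbb S^2)}$ by $C\int(|\nabla f|^2+r^{-2}f^2)\dd x$, the integral being over the concentric shell with radii $r$ and $2r$. With \eqref{en}, this gives
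\[
\|\Phi\|_{L^2(\mathcal O)}\lesssim\eps r_0^{-1/2},\qquad\|\Phi\|_{H^N(\mathcal O)}\lesssim\eps r_0^{-1/2+3/4}.
\]
We conclude by interpolation and the embedding $H^{j+3}(\mathcal O)\subset C^j(\mathcal O)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

Assume \eqref{boot} for some $T<\min\{T^*,T_\eps\}$.

\smallskip
\textbf{Step 1.} \emph{A transport equation.} Let $\zeta=r\p_t\Phi$. By \eqref{frame}, $\p_\tau(r\Phi)=D\zeta+\Co\,\Gamma\Phi$. Since $YD=0$, Lemma \ref{box} gives
\[
r^2\Box\Phi=-2Y\zeta+\Co\,\Gamma^{\le2}\Phi .
\]
The quadratic part of the right side of \eqref{pot} is $2\nabla\Phi\cdot\nabla\p_t\Phi+p''(1)\p_t\Phi\,\Delta\Phi$. By \eqref{frame} it equals
\[
2\kappa D^{-1}r^{-2}\zeta\,\p_\tau\zeta+r^{-1}\Co\,\Gamma\Phi\,\p^2\Phi+r^{-1}\Co\,\p\Phi\,\Gamma\p\Phi .
\]
Therefore
\begin{equation}\label{burgers}
r\p_r\zeta+\kappa D^{-1}\zeta\,\p_\tau\zeta=\mathcal R ,
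\end{equation}
where $\mathcal R$ is a sum of terms of the following three types, with $f$ smooth:
\[
\Co\,\Gamma^{\le2}\Phi,\qquad r\Co\,Z^{I_1}\Phi\,Z^{I_2}\p\Phi\quad(|I_1|+|I_2|\le2),\qquad r^2f(\p\Phi)\,\p\Phi\,\p\Phi\,\p^2\Phi .
\]
We differentiate at most $k$ times and use Lemma \ref{point}. In terms of the third type, we use \eqref{boot} for all factors but the last. Since $k\le N/2+1$ and $N\ge60$, we find for $r\ge8R_0$
\[
|Z^{\le k}\mathcal R|\le C\eps\,r^{-\frac12+\frac{3(k+8)}{4N}}\le C\eps\,r^{-1/80}.
\]

\textbf{Step 2.} \emph{Integration along outgoing rays.} Let $M(r)$ be the supremum of $|(\p_\tau,\Gamma)^{\le k}\zeta|$ over $\tau\le T-r$ and $\theta\in\mathbb S^2$. Proposition \ref{unif} and Sobolev embedding give $|\p^{\le k}\p\Phi|\le C\eps$ for $|y|\le9R_0$. In particular $M(8R_0)\le C\eps$. Commuting \eqref{burgers} with $(\p_\tau,\Gamma)^I$, $|I|\le k$, we get
\[
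\big|(r\p_r+\kappa D^{-1}\zeta\,\p_\tau)(\p_\tau,\Gamma)^I\zeta\big|\le C|\kappa|M(r)^2+C\eps r^{-1/80}.
\]
Along the integral curves of this field, $|\dd\tau/\dd r|\le C\eta<1$. Hence $t$ decreases when we follow them down to $r=8R_0$, and they stay in $\{t\le T\}$. It follows that
\[
M(r)\le C_1\eps+C_1|\kappa|\int_{8R_0}^rM(s)^2\frac{\dd s}s .
\]
Thus $M(r)\le2C_1\eps$ whenever $2C_1^2|\kappa|\eps\log r\le1$. If $\kappa=0$, this is no restriction. If $\kappa\ne0$, it holds on the support of $\Phi$, where $r\le T+R_*$, provided $c_0$ and $\eps_0$ are small.

\smallskip
\textbf{Step 3.} \emph{Conclusion.} By \eqref{frame}, $r\nabla\Phi=-\theta\zeta+\Co\,\Gamma\Phi$. Moreover $|Z^{\le k+1}\Phi|\le C\eps$ for $r\ge8R_0$, by Lemma \ref{point}. Hence $\mathcal A\le C_2\eps$ on $[0,T]$, with $C_2$ independent of $T$.

The function $\mathcal A$ is continuous and $\mathcal A(0)\le C\eps$. For $\eps_0$ small, a continuity argument therefore gives $\mathcal A\le C_2\eps\le\eta/2$ on $[0,\min\{T^*,T_\eps\})$. Together with Proposition \ref{unif}, this yields \eqref{bounds} on that interval. If $T^*<T_\eps$, then $(\rho-1,u)$ has bounded support up to $T^*$, so its $H^N$ norm stays bounded and the solution can be continued. Thus $T^*\ge T_\eps$. \qed

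\section{Proofs of Theorems \ref{thmK} and \ref{sharp}}\label{sec7}

\begin{proof}[Proof of Theorem \ref{thmK}]
\textbf{Step 1.} \emph{Compactness.} Suppose that (1) fails for some $\alpha$, along a sequence of solutions with $\eps_i\to0$, at times $t_i\to\infty$. By Section \ref{sec6}, \eqref{low} holds with $C_2\eps_i$ in place of $\eta$. A subsequence of $\eps_i^{-1}(\varphi,\xi)(t_i+\cdot)$ thus converges in $C^k$, on compact subsets of $(-\infty,0]\times\overline\F$, to some $(\varphi^\infty,\xi^\infty)$. We have
\[
\Box\varphi^\infty=0,\qquad\p_\nu\varphi^\infty=\xi^\infty\cdot K,\qquad\sup_{t\le0}\|\p\varphi^\infty(t)\|_{L^2(\F)}\le C .
\]
By Lemma \ref{enth} and the bound $r|\Gamma\p_t\Phi|\le C\eps$, the function $f_0=\p_t\varphi^\infty$ satisfies
\begin{equation}\label{lim}
\Box f_0=0,\qquad\p_\nu f_0=\K f_0,\qquad|\tilde\p f_0|\le C|y|^{-2}\ \text{ for }|y|\ge2R_* .
\end{equation}
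We show below that $f_0=0$. Then $\varphi^\infty$ is harmonic, and $\nabla\varphi^\infty=\sum\xi^\infty_j\nabla\phi_j$. So the left side of (1) is $o(\eps_i)$ on bounded sets. It is also $O(\eps_i/\langle y\rangle)$ by \eqref{bounds}, which gives a contradiction.

\smallskip
\textbf{Step 2.} \emph{A Liouville property.} Let $A\ge0$ be the self-adjoint operator on $L^2(\F)$ defined by the form $\int_\F|\nabla f|^2+\int_{\p\So}\bar f\,\K f$ on $H^1(\F)$. Its kernel is trivial. It has no positive eigenvalue either, since by Rellich's theorem and analyticity an $L^2$ solution of the Helmholtz equation in $\F$ vanishes. The RAGE theorem \cite[Theorem XI.115]{ReS} then states that, for every compact operator $\mathcal C$ and every $g\in L^2$, the time averages of $\|\mathcal Ce^{it\sqrt A}g\|^2$ tend to zero.

Take $\chi\in C_c^\infty(0,1)$ and convolve in time. The function $\chi*f_0=\chi'*\varphi^\infty$ and all its time derivatives are bounded in $H^1(\F)$, and they solve $(\p_t^2+A)f=0$. Hence $f=\p_t(\chi*f_0)$ equals $\operatorname{Re}e^{it\sqrt A}g$ for some $g\in D(A)$. It also satisfies \eqref{lim}. Set
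\[
\mathcal H(t,R)=\int_{\F_R}|\p f(t)|^2+\int_{\p\So}f\,\K f .
\]
By elliptic regularity, $g\mapsto(g,\sqrt Ag)$ is compact from $D(A)$ to $H^1(\F_R)\times L^2(\F_R)$. Therefore $\liminf_{t\to-\infty}\mathcal H(t,R)=0$. For $R\ge2R_*$, the energy identity in an outgoing cone gives
\[
\mathcal H(0,R+|t|)=\mathcal H(t,R)+\int_t^0\!\!\int_{|y|=R+s-t}|\tilde\p f|^2\,\dd S\,\dd s\le\mathcal H(t,R)+\frac{C_\chi}R .
\]
Letting $t\to-\infty$ along a suitable sequence, and then $R\to\infty$, we find that $f$ has zero energy. So $f=0$ for every $\chi$, and $f_0$ is independent of time. Then $f_0\in\ker A=\{0\}$. This proves (1).

\smallskip
\textbf{Step 3.} \emph{The equation of motion.} Since $\int_{\p\So}K=0$, we have $\nabla^i\phi_j=O(|y|^{-2-i})$. Define
\[
\mathcal I_j=(\M\xi)_j+\int_\F\rho V\cdot\nabla\phi_j .
\]
Test the momentum equation against $\nabla\phi_j$. The pressure contributes $-\int_\F\nabla p\cdot\nabla\phi_j=\int_{\p\So}pK_j$, which cancels the pressure term in \eqref{ode}. Hence
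\begin{equation}\label{impulse}
\mathcal I_j'=\mathcal B_j(\xi)+\int_\F\rho\big(\nabla^2\phi_j(V,b)-(\omega\times V)\cdot\nabla\phi_j\big).
\end{equation}
Let $\mathcal G_j(\xi)$ be the quadratic form obtained on the right by taking $\rho=1$ and $V=V_\xi:=\sum\xi_i\nabla\phi_i$. The same computation applies to incompressible potential flow. It shows that Kirchhoff's equations are $(\M+\M_a)\xi'=\mathcal G(\xi)$.

Apply (1) with a small number $\alpha_1^2$ in place of $\alpha$. With \eqref{bounds}, it gives $|\rho-1|+|V-V_\xi|\le C\alpha_1\eps\langle y\rangle^{-1/2}$ after the initial layer. Hence
\[
|\mathcal I-(\M+\M_a)\xi|\le C\alpha_1\eps,\qquad|\mathcal I'-\mathcal G(\xi)|\le C\alpha_1\eps^2 .
\]
Both $\xi$ and $\xi^K$ are $O(\eps)$, by conservation of energy. Gr\"onwall's lemma gives
\[
|\xi-\xi^K|(t)\le C\alpha_1\eps\,e^{C\eps(t-t_1)},
\]
and (2) follows by choosing $\alpha_1$ small in terms of $\alpha$.
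\end{proof}

\begin{rmk}
The velocity of the body can indeed be of order $\eps$ after the initial layer. Given a small $\xi_0$, prescribe $\varphi=0$ and $\p_\nu\varphi=\xi\cdot K$ on $\p\So$. Then \eqref{ode} becomes a closed ODE. The boundary is noncharacteristic for the second order equation of $\varphi$, which therefore determines the Taylor series of $\varphi$ in $d$. Truncating this series and cutting it off gives, at $t=0$, compatible data of size $\eps\simeq|\xi_0|$ with $\mathcal I(0)=\M\xi_0+O(\eps^2)$. By \eqref{impulse}, $\mathcal I'=O(\eps^2)$. So after the initial layer $\xi$ is close to $(\M+\M_a)^{-1}\M\xi_0$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{sharp}]
We adapt the classical argument for radial waves \cite{Jo}. For a radial flow with radial velocity $\mathsf v$, put $s=|x|$ and $\sigma_\pm=\mathsf v\pm\int_1^\rho c(\rho')\,\dd\rho'/\rho'$. With $\p_\pm=\p_t+(\mathsf v\pm c)\p_s$,
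\[
\p_-\sigma_-=\frac{c(\sigma_++\sigma_-)}s,\qquad\p_+(s\sigma_+)=\mathsf v\sigma_+-c\sigma_-,\qquad\mathsf v+c=1+\frac\kappa2\sigma_++O(|\sigma_-|+\sigma_+^2).
\]
Fix a small $\lambda>0$ and $g\in C_c^\infty(R_*-2\lambda,R_*)$ with $0\le g\le1=g(R_*-\lambda)$. Take the data $\xi_0=0$, $\sigma_-=0$, $s\sigma_+=\operatorname{sgn}(\kappa)\eps_1g$, where $\eps_1$ is a small fixed multiple of $\eps$. The gas is at rest near the body, so these data satisfy the assumptions of Theorem \ref{main}.

Let $s_1(t)$ be the outgoing characteristic issued from $R_*-\lambda$. Consider the strip $s_1(t)\le s\le R_*+t$, as long as its width is at most $2\lambda$ and $s|\sigma_\pm|\le2\eps_1$ in it. By \eqref{energy} the body stays in $\{s\le R_*/2+C\eps t\}$, away from the strip. The set $\{s\ge s_1(t)\}$ is a domain of determinacy, so the flow is radial there by local uniqueness.

An incoming characteristic spends a time at most $2\lambda$ in the strip, and $\sigma_-=0$ where it enters. Hence $|\sigma_-|\le C\lambda\eps_1s^{-2}$, and then $|\p_+(s\sigma_+)|\le C(\lambda+\eps_1)\eps_1s^{-2}$. For $\lambda$ and $\eps$ small, $s\sigma_+$ thus varies by at most $\eps_1/2$ along outgoing characteristics, and
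\[
s_1'-1\ge\frac{|\kappa|\eps_1}{4s_1}-\frac{C(\lambda+\eps_1)\eps_1}{s_1^2}\ge\frac{|\kappa|\eps_1}{8(R_*+t)} .
\]
All our assumptions on the strip are improved, so they persist. Consequently $s_1$ meets the characteristic $s=R_*+t$ before the time $R_*\exp(8\lambda/(|\kappa|\eps_1))$. This is impossible for a $C^1$ solution.
\end{proof}

\appendix
\section{An estimate in a boundary layer}

\begin{lem}\label{collar}
There are $d_0\in(0,1)$ and $\eta_1,C>0$ with the following property. Let $I$ be an open interval of length at least $1$. Let $a$ be symmetric, satisfy \eqref{conormal}, and be such that $\|a-g_0\|_{C^2(I\times\{d\le1\})}\le\eta_1$. Then every $v\in H^2$ with compact support in $I\times\{0\le d<d_0\}$ satisfies
\[
\|v\|_{H^1}\le C\big(\|Pv\|_{L^2}+\|\p_\nu v-\K v\|_{H^{1/2}(\R\times\p\So)}+\|v\|_{L^2}\big),
\]
where all norms are taken in space and time.
\end{lem}

\begin{proof}
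We write $\|\cdot\|$ for the $L^2$ norm and a prime for $\p_d$. Since $\|\K v\|_{H^{1/2}}\lesssim\|v\|_{H^1}$, it is enough to prove that, for small $d_0$ and with $C$ independent of $d_0$,
\begin{equation}\label{A1}
\|v\|_{H^1}\le Cd_0^{1/2}\big(\|Pv\|+\|v'|_{d=0}\|_{H^{1/2}}+\|v\|_{H^1}\big)+C_{d_0}\|v\| .
\end{equation}

\textbf{Step 1.} \emph{Localization.} Estimate \eqref{A1} is insensitive to first order terms in $P$. We may thus use a partition of unity on $\p\So$ and work in one chart. Let $\nabla_*$ be the gradient in the three tangential variables, time included. After division by the coefficient of $\p_d^2$, we may replace $P$ by
\[
\tilde P=\p_d^2+2\beta\cdot\nabla_*\p_d+\nabla_*\cdot(A\nabla_*),
\]
where $\beta|_{d=0}=0$ by \eqref{conormal}. If $a=g_0$, then $A=\operatorname{diag}(-1,\gamma_d^{-1})$, where $\gamma_d$ is the metric of the parallel surface at distance $d$. By strict convexity, $\p_d\gamma_d^{-1}$ is negative definite. Hence, for $\eta_1$ small, there are $\vartheta,c_1>0$ with
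\begin{equation}\label{A2}
A'+\vartheta A\le-c_1I .
\end{equation}
We extend the coefficients to $\R^3\times[0,1]$, keeping \eqref{A2}, the condition on $\beta$ and uniform $C^2$ bounds. To do so, extend $a-g_0$ in time by a higher order reflection. Then, outside the chart, interpolate with frozen coefficients using a cutoff independent of $d$.

Decompose $v=v_0+\sum v_\lambda$, where $v_\lambda=\Delta_\lambda v$ are the Littlewood--Paley pieces in the tangential variables at dyadic frequencies $\lambda\ge d_0^{-3/2}$. Every term of $\tilde P-\p_d^2$ contains a tangential derivative. So the standard commutator estimate, applied at fixed $d$, gives
\begin{equation}\label{A3}
\sum_\lambda\|\tilde Pv_\lambda\|^2\le C\big(\|\tilde Pv\|^2+\|v\|_{H^1}^2\big).
\end{equation}
For the low frequencies, $\|\nabla_*v_0\|\le C_{d_0}\|v\|$ and $\|v_0''\|\le C\|\tilde Pv\|+C_{d_0}\|v\|_{H^1}$. By interpolation in $d$, $\|v_0\|_{H^1}$ is bounded by the right side of \eqref{A1}.

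\smallskip
\textbf{Step 2.} \emph{High frequencies.} Fix $\lambda$, write $\psi=v_\lambda$, extended by zero for $d\ge d_0$, and put
\[
n^2=d_0^{-1}\|\psi'\|^2+\lambda^2\|\psi\|^2 .
\]
Let $f_0$ be smooth and nondecreasing, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. For a constant $K_0\ge1$ set
\[
s=K_0\lambda^{-2/3},\qquad f(d)=f_0(d/s)+d/d_0,\qquad M\psi=f\psi'+\tfrac12(f'-\vartheta f)\psi .
\]
On $[0,d_0]$ we have $f+d\,f'\le C$, $f'\le C\lambda^{2/3}$ and $|f'''|\le CK_0^{-3}\lambda^2f$. Since $f(0)=f''(0)=0$, integration by parts gives
\begin{equation}\label{A4}
\begin{aligned}
-\int\tilde P\psi\,M\psi={}&\int f'\psi'^2-\frac12\int f\,(A'+\vartheta A)(\nabla_*\psi,\nabla_*\psi)-\frac14\int f'''\psi^2\\
&+\frac{f'(0)}2\int_{d=0}\psi\psi'+\mathrm{Err},
\end{aligned}
\end{equation}
where
\[
\mathrm{Err}=-\frac\vartheta2\int(f\psi'^2+f'\psi\psi')+\int(\nabla_*\cdot\beta)f\psi'^2+\int(f'-\vartheta f)\,\psi'\,\nabla_*\cdot(\beta\psi).
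\]
We fix $K_0$ large, independently of $d_0$. By \eqref{A2} and the frequency localization, the first line on the right of \eqref{A4} then dominates $\int f'\psi'^2+\lambda^2\int f\psi^2$. This quantity in turn dominates $n^2$. Indeed $f'\ge d_0^{-1}$ everywhere, $f'\ge s^{-1}$ on $[0,s]$, and $f\ge\frac12$ on $[s/2,\infty)$, while Poincar\'e's inequality gives
\[
\lambda^2\int_{d\le s}\psi^2\le CK_0^3\,s^{-1}\int_{d\le s}\psi'^2+C\lambda^2\int_{s/2\le d\le s}\psi^2 .
\]

For the other terms we use $|\beta|\le Cd$, $\lambda^{-1/3}\le d_0^{1/2}$, and $\|\psi|_{d=0}\|^2\le2\|\psi\|\|\psi'\|\le2\lambda^{-1}n^2$. They give
\[
|\mathrm{Err}|\le Cd_0^{1/2}n^2,\qquad\|M\psi\|\le Cd_0^{1/2}n,\qquad f'(0)\int_{d=0}|\psi\psi'|\le Cd_0^{1/2}\lambda^{1/2}\|\psi'|_{d=0}\|\,n .
\]
For $d_0$ small, \eqref{A4} therefore yields
\[
\|v_\lambda\|_{H^1}\le Cn\le Cd_0^{1/2}\big(\|\tilde Pv_\lambda\|+\lambda^{1/2}\|v_\lambda'|_{d=0}\|\big).
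\]
Summing the squares and using \eqref{A3}, we obtain \eqref{A1}.
\end{proof}

\end{document}
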